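\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\numberwithin{equation}{section}

\begin{document}

\title[The quasilinear Lane-Emden system]{Classification of fast decaying solutions to the quasilinear Lane-Emden system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the positive solutions to $-\Delta_p u=v^a$, $-\Delta_q v=u^b$, in $\R^N$ and in $\R^N\setminus\{0\}$, with one component in the scale invariant Lebesgue space near infinity. For all $p,q\in(1,N)$ and $ab>(p-1)(q-1)$, these solutions are radial, and there is at most one of them up to scaling and translation.
\end{abstract}

\maketitle

\section{Introduction and main results}

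A basic problem about the Lane-Emden system
\begin{equation}\label{sys}
-\Delta_p u=v^a,\qquad -\Delta_q v=u^b
\end{equation}
is to determine its positive solutions in the whole space. Throughout the paper
\[
p,q\in(1,N),\qquad a,b>0,\qquad \Lambda:=\frac{ab}{(p-1)(q-1)}>1 .
\]
The system is invariant under the scaling $(u,v)\mapsto(\ell^\alpha u(\ell x),\ell^\beta v(\ell x))$, where $\alpha,\beta>0$ are determined by
\begin{equation}\label{ab}
a\beta=(p-1)\alpha+p,\qquad b\alpha=(q-1)\beta+q .
\end{equation}
The fundamental solutions of the two operators decay with the exponents
\[
\mu_p:=\frac{N-p}{p-1},\qquad \mu_q:=\frac{N-q}{q-1}.
\]

We first recall the semilinear case $p=q=2$. On the critical hyperbola $\alpha+\beta=N-2$ the natural energy space is $L^{N/\alpha}\times L^{N/\beta}$. Lions \cite{Lions} found a radial solution in this space, and Hulshof and van der Vorst \cite{HV} proved its uniqueness and computed its decay. Chen, Li and Ou \cite{CLO} obtained the radial symmetry of finite energy solutions from an equivalent integral system. Below the hyperbola there are no positive radial solutions \cite{Mit}. The Lane-Emden conjecture asserts that there are no positive solutions at all; see \cite{PQS,Sou} and the proof given in the recent preprint \cite{OAI}.

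We turn to the single quasilinear equation $-\Delta_pu=u^a$. Its subcritical Liouville theorem is due to Serrin and Zou \cite{SZ}. At the critical exponent, the finite energy solutions were classified in \cite{DMMS,Vet,Sci}, and Zhang \cite{Zha} has now removed the energy assumption. Esposito, Muglia, Sciunzi and Vuono \cite{EMSV} proved that the singular solutions of the subcritical equation in $\R^N\setminus\{0\}$ that belong to $L^{N/\alpha}$ near infinity are radial. They are then described by the ODE analysis of Bidaut-V\'eron \cite{BV}. For the local behaviour at the singularity see \cite{XY}.

Much less is known about \eqref{sys} when $(p,q)\neq(2,2)$. In general the system has no variational structure, no Kelvin transform and no equivalent integral form. Its radial solutions have been studied since the work of Cl\'ement, Man\'asevich and Mitidieri \cite{CMM}, in particular in \cite{BVG}. Without symmetry, there are Liouville theorems for supersolutions \cite{BVP} and symmetry results in bounded domains \cite{ACM,MRS}. For $p=q\le2$, the decay of integrable solutions has been obtained from Wolff potentials, see \cite{Vil}. Radial symmetry is known for the corresponding system of Wolff integral equations \cite{CL}. This does not apply to \eqref{sys}, whose solutions are only comparable to Wolff potentials. The classification in \cite{CDL} concerns a different system, of Schr\"odinger type. To our knowledge, it was open whether the finite energy solutions of \eqref{sys} are radial and unique, even for $p=q\ne 2$.

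We answer this question for all values of the parameters, and we allow a singularity at the origin. A solution is called \emph{fast decaying} if
\begin{equation}\label{H}\tag{$\mathcal H$}
\lim_{r\to\infty}\int_{B_{2r}\setminus B_r}u^{N/\alpha}\,dx=0 .
\end{equation}
This holds if $u\in L^{N/\alpha}$ outside a ball, and also if $u=o(|x|^{-\alpha})$. It is equivalent to the same condition on $v^{N/\beta}$, by Lemma \ref{small} below. Hence we may exchange the two equations, and we always assume that
\begin{equation}\label{order}
a\mu_q\ge b\mu_p .
\end{equation}
The decay of $v$ is then described by
\[
\Psi(r):=\begin{cases}
r^{-\frac{b\mu_p-q}{q-1}}&\text{if } b\mu_p<N,\\
r^{-\mu_q}(\log r)^{\frac1{q-1}}&\text{if } b\mu_p=N,\\
r^{-\mu_q}&\text{if } b\mu_p>N,
\end{cases}
\qquad
\nu:=\min\Big\{\mu_q,\frac{b\mu_p-q}{q-1}\Big\}.
\]
Our main result is the following.

\begin{thm}\label{main}
Let $(u,v)$ be a fast decaying positive solution to \eqref{sys} in $\R^N\setminus\{0\}$. Then $\alpha<\mu_p$, $\beta<\mu_q$, and the following hold.
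\begin{itemize}
\item[(i)] The functions $u$ and $v$ are radial and strictly decreasing about a common point. If the singularity is not removable, this point is the origin.
\item[(ii)] The functions $|x|^{\mu_p}u(x)$ and $v(x)/\Psi(|x|)$ have positive finite limits at infinity.
\item[(iii)] Every other fast decaying positive solution in $\R^N\setminus\{0\}$ is obtained from $(u,v)$ by scaling and, when the singularity is removable, by a translation.
\end{itemize}
\end{thm}

The theorem covers solutions in $\R^N$, and it shows that regular and singular fast decaying solutions never coexist. If $p=q$ and $a=b$, then (iii), applied to $(u,v)$ and $(v,u)$, forces $u=v$. In this case we recover the symmetry results of \cite{DMMS,Vet,Sci,EMSV} for locally bounded solutions.

Let us call the parameters \emph{subcritical} if \eqref{sys} has no positive radial solution in $\R^N$. In this range the classification is complete.

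\begin{thm}\label{exist}
Assume that the parameters are subcritical. Then there is no fast decaying positive solution in $\R^N$. In $\R^N\setminus\{0\}$ there is one if and only if $\alpha<\mu_p$ and $\beta<\mu_q$. It is singular, radial, and unique up to scaling.
\end{thm}

For each pair $p,q$, the existence statement applies to a nonempty open set of exponents $(a,b)$, see Remark \ref{open}. We do not determine the subcritical range explicitly. Nor do we prove the quasilinear Lane-Emden conjecture, that is, nonexistence in this range without \eqref{H}.

Solutions are understood as follows.

\begin{defn}
A positive solution to \eqref{sys} in an open set $D$ is a pair of positive functions $u,v\in C^1(D)$ that satisfy \eqref{sys} in the sense of distributions. For $D=\R^N\setminus\{0\}$, the singularity is removable if the pair extends to a positive solution in $\R^N$.
\end{defn}

\begin{rem}\label{reg}
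We use the following known facts about $-\Delta_pu=f$.
\begin{itemize}
\item[(a)] A bounded weak solution with bounded $f$ satisfies interior $C^{1,\gamma}$ estimates in terms of $\|u\|_\infty$ and $\|f\|_\infty$, see \cite{DiB,Tol}. In particular, our definition includes all locally bounded positive weak solutions.
\item[(b)] If $f$ is H\"older continuous, then $u$ is $C^2$ where $\nabla u\ne0$. Where two such solutions both have nonzero gradient, their difference solves a linear, locally uniformly elliptic equation with locally bounded coefficients. The strong maximum principle and Hopf's lemma apply to it.
\item[(c)] If $f\in L^\infty_{loc}$, then $|\nabla u|^{p-2}\nabla u\in W^{1,2}_{loc}$, see \cite[Theorem 2.1]{CM}.
\end{itemize}
\end{rem}

The first step towards Theorem \ref{main} is a sharp estimate at infinity. We write $f\asymp g$ if $f/g$ lies between two positive constants for large $|x|$.

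\begin{thm}\label{decay}
Let $(u,v)$ be a fast decaying positive solution to \eqref{sys} in an exterior domain. Then $\alpha<\mu_p$, $\beta<\mu_q$, $a\nu>N$, and
\begin{equation}\label{size}
u\asymp|x|^{-\mu_p},\qquad v\asymp\Psi(|x|),
\end{equation}
\begin{equation}\label{grad}
\lim_{|x|\to\infty}\frac{|x||\nabla u|}{u}=\mu_p,\qquad
\lim_{|x|\to\infty}\frac{|x||\nabla v|}{v}=\nu .
\end{equation}
\end{thm}

The second step is symmetry in one direction.

\begin{thm}\label{sym}
Let $(u,v)$ be a fast decaying positive solution to \eqref{sys} in $\R^N\setminus\{0\}$. Then $u$ and $v$ are both symmetric with respect to a hyperplane $\{x_1=\lambda\}$. If the singularity is not removable, one can take $\lambda=0$.
\end{thm}

The proof uses the moving plane method \cite{GNN,BN}. For one equation, the arguments of \cite{Sci,EMSV} treat a neighbourhood of infinity by a weighted Hardy inequality. In our case $v$ can decay more slowly than the fundamental solution, and then its source term is not a perturbation. We therefore compare small powers of $u$ and $v$ pointwise, which only requires the product of the two coupling coefficients to be small. On bounded sets we follow ideas of Damascelli and Sciunzi \cite{DS}, in a form that needs no restriction on $p,q$ and no gradient bound at the singularity.

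The rest of the paper is arranged in this way.
\begin{itemize}
\item Section \ref{s2} contains the estimates \eqref{size}.
\item Section \ref{s3} deals with the gradients and completes the proof of Theorem \ref{decay}.
\item Section \ref{s4} contains the proof of Theorem \ref{sym}.
\item Section \ref{s5} studies radial solutions and proves Theorems \ref{main} and \ref{exist}.
\end{itemize}

\section{Asymptotic estimates of solutions}\label{s2}

In this section and the next one, $(u,v)$ is a fast decaying positive solution in an exterior domain. We first turn \eqref{H} into a pointwise statement, by a point selection argument like the one in \cite{PQS}.

\begin{lem}\label{small}
As $|x|\to\infty$, we have $u=o(|x|^{-\alpha})$ and $v=o(|x|^{-\beta})$.
\end{lem}

\begin{proof}
Set $M=u^{1/\alpha}+v^{1/\beta}$, and suppose that $|x_k|M(x_k)\ge\delta>0$ with $|x_k|\to\infty$. Let $d_k(y)=|x_k|/2-|y-x_k|$, and let $y_k$ maximize $d_kM$ on $\{d_k\ge0\}$. Then $d_k(y_k)M(y_k)\ge\delta/2$, and $M\le2M(y_k)$ in the ball with centre $y_k$ and radius $d_k(y_k)/2$. With $\ell_k=1/M(y_k)$, the functions
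\[
u_k(x)=\ell_k^\alpha u(y_k+\ell_kx),\qquad v_k(x)=\ell_k^\beta v(y_k+\ell_kx)
\]
solve \eqref{sys} in $B_{\delta/4}$, are uniformly bounded there, and satisfy $u_k(0)^{1/\alpha}+v_k(0)^{1/\beta}=1$. Moreover $\int_{B_{\delta/4}}u_k^{N/\alpha}\to0$ by \eqref{H}. A subsequence converges in $C^1_{loc}$ to a solution whose first component vanishes. By the first equation the second component vanishes too. This contradicts the normalization at $0$.
\end{proof}

For a function $m\geq 0$ we put
\[
I_pm(r):=\int_r^\infty\big(t^{1-N}m(t)\big)^{\frac1{p-1}}dt .
\]
If $m$ is positive and $C^1$, and the integral converges, then the radial function $I_pm$ satisfies $-\Delta_p(I_pm)=r^{1-N}m'$. For $\kappa>p$ let
\[
\Phi_{p,\kappa}(r):=\begin{cases}
r^{-\frac{\kappa-p}{p-1}}&\text{if }\kappa<N,\\
r^{-\mu_p}(\log r)^{\frac1{p-1}}&\text{if }\kappa=N,\\
r^{-\mu_p}&\text{if }\kappa>N.
\end{cases}
\]

\begin{lem}\label{barrier}
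Let $r\ge2$ and $\kappa>p$. Let $U$ be a positive $C^1$ function on $\{|x|\ge r\}$ that tends to zero at infinity and solves $-\Delta_pU=f\ge0$, with $f$ continuous.
\begin{itemize}
\item[(i)] We have $U\ge c|x|^{-\mu_p}$. If $f\ge k|x|^{-\kappa}$ with $k>0$, then $U\ge c\,\Phi_{p,\kappa}(|x|)$.
\item[(ii)] If $f\le K|x|^{-\kappa}$, then $U\le C\,\Phi_{p,\kappa}(|x|)$. If in addition $\kappa<N$, then
\begin{equation}\label{expl}
U(x)\le C_0\Big(\frac r{|x|}\Big)^{\mu_p}\max_{\partial B_r}U+C_0K^{\frac1{p-1}}|x|^{-\frac{\kappa-p}{p-1}},
\end{equation}
where $C_0$ depends only on $N,p,\kappa$.
\end{itemize}
\end{lem}

\begin{proof}
Let $m(t)=m_0+m_1\int_r^ts^{N-1-\kappa}ds$, with $m_0>0$ and $m_1\ge0$. Then $-\Delta_p(I_pm)=m_1|x|^{-\kappa}$. We have $I_pm=m_0^{1/(p-1)}|x|^{-\mu_p}/\mu_p$ if $m_1=0$, and $I_pm\asymp\Phi_{p,\kappa}$ if $m_1>0$. Since $U$ and $I_pm$ tend to zero, the weak comparison principle applies in $\{|x|>r\}$.

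For (i), take $m_0$ small, and $m_1$ equal to zero or small. For (ii), take $m_0=(\mu_pr^{\mu_p}\max_{\partial B_r}U)^{p-1}$ and $m_1=K$. If $\kappa<N$, then $m(t)\le m_0+Kt^{N-\kappa}/(N-\kappa)$, which gives \eqref{expl}.
\end{proof}

\begin{prop}\label{twosided}
We have $\alpha<\mu_p$, $\beta<\mu_q$, $a\nu>N$, and \eqref{size} holds.
\end{prop}

\begin{proof}
Lemma \ref{small} and Lemma \ref{barrier}(i) give $\alpha<\mu_p$ and $\beta<\mu_q$. By \eqref{ab}, it follows that $p<a\beta<N$ and $q<b\alpha<N$. Set
\[
X(r)=\sup_{|x|\ge r}|x|^\alpha u,\qquad Y(r)=\sup_{|x|\ge r}|x|^\beta v .
\]
These functions decrease to zero. We apply \eqref{expl} to $u$ with $\kappa=a\beta$, and to $v$ with $\kappa=b\alpha$. For $L>1$ and large $r$ we get
\begin{align*}
X(Lr)&\le CL^{\alpha-\mu_p}X(r)+CY(r)^{\frac a{p-1}},\\
Y(Lr)&\le CL^{\beta-\mu_q}Y(r)+CX(r)^{\frac b{q-1}},
\end{align*}
with $C$ independent of $L$ and $r$. Since $\Lambda>1$, there is $\gamma$ with $\frac{q-1}b<\gamma<\frac a{p-1}$. If we fix $L$ large, the function $F=X+Y^\gamma$ satisfies $F(Lr)\le F(r)/2$ for all large $r$. Hence $F$ decays like a power.

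Let $\bar\alpha$ be the supremum of the numbers $s$ such that $u=O(|x|^{-s})$, and define $\bar\beta$ in the same way for $v$. We have proved that $\alpha<\bar\alpha\le\mu_p$ and $\beta<\bar\beta\le\mu_q$. By Lemma \ref{barrier}(ii),
\[
\bar\alpha\ge\min\Big\{\mu_p,\frac{a\bar\beta-p}{p-1}\Big\},\qquad
\bar\beta\ge\min\Big\{\mu_q,\frac{b\bar\alpha-q}{q-1}\Big\}.
\]
We claim that $a\bar\beta>N$. Suppose that $a\bar\beta\le N$. If also $b\bar\alpha\le N$, then \eqref{ab} gives
\[
\bar\alpha-\alpha\ge\frac a{p-1}(\bar\beta-\beta)\ge\Lambda(\bar\alpha-\alpha),
\]
which is false. If $b\bar\alpha>N$, then $\bar\beta=\mu_q$, and \eqref{order} gives $a\bar\beta\ge b\mu_p\ge b\bar\alpha>N$. This is false as well, so the claim holds.

Lemma \ref{barrier}, with some $\kappa>N$, now yields $u\asymp|x|^{-\mu_p}$. Since $b\mu_p>b\alpha>q$, the same lemma yields $v\asymp\Phi_{q,b\mu_p}=\Psi$. In particular $\bar\beta=\nu$, so $a\nu>N$.
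\end{proof}

\section{Gradient estimates}\label{s3}

We estimate the gradients by blowing down, as in \cite{Sci,EMSV}. The limits are identified by the next lemma. Its case $s=\mu_p$ is classical \cite{KV}.

\begin{lem}\label{liou}
Let $0<s\le\mu_p$ and $c\ge0$, with $c=0$ if $s=\mu_p$. Let $U\in C^1(\R^N\setminus\{0\})$ solve $-\Delta_pU=c|x|^{-s(p-1)-p}$. If $|x|^sU$ lies between two positive constants, then it is constant.
\end{lem}

\begin{proof}
Let $B_+$ and $B_-$ be the supremum and the infimum of $|x|^sU$. Take a sequence $x_k$ along which $B_\pm$ is approached. A subsequence of $|x_k|^sU(|x_k|x)$ converges in $C^1_{loc}(\R^N\setminus\{0\})$ to a solution $U_\pm$ of the same equation. The function $U_+$ touches $B_+|x|^{-s}$ from below, and $U_-$ touches $B_-|x|^{-s}$ from above. At contact points the gradients do not vanish, so Remark \ref{reg}(b) applies. We have
\[
-\Delta_p|x|^{-s}=h|x|^{-s(p-1)-p},\qquad h=(p-1)s^{p-1}(\mu_p-s).
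\]
If $s<\mu_p$, we compare second derivatives at the contact points. This gives $hB_+^{p-1}\le c\le hB_-^{p-1}$, so $B_+=B_-$.

If $s=\mu_p$, the contact sets are open and closed, so $U_\pm=B_\pm|x|^{-s}$. The flux $\int_{\partial B_r}|\nabla U|^{p-2}\partial_rU$ does not depend on $r$ and is unchanged by the rescaling. Thus $U_+$ and $U_-$ have the same flux, and again $B_+=B_-$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{decay}]
By Proposition \ref{twosided}, only \eqref{grad} remains. For $r_k\to\infty$, set $u_k(x)=r_k^{\mu_p}u(r_kx)$ and $v_k(x)=v(r_kx)/\Psi(r_k)$. Then
\[
-\Delta_pu_k=r_k^Nv(r_kx)^a,\qquad -\Delta_qv_k=\tau(r_k)u_k^b,
\]
where
\begin{equation}\label{tau}
\tau(r):=r^{q-b\mu_p}\Psi(r)^{1-q}.
\end{equation}
The first right-hand side tends to zero locally uniformly, because $a\nu>N$. Moreover $\tau\equiv1$ if $b\mu_p<N$, and $\tau(r)\to0$ otherwise.

By \eqref{size}, a subsequence of $(u_k,v_k)$ converges in $C^1_{loc}(\R^N\setminus\{0\})$ to a pair $(U,V)$, with $|x|^{\mu_p}U$ and $|x|^\nu V$ between positive constants. Lemma \ref{liou} gives first $U=A|x|^{-\mu_p}$ and then, with $q$ in place of $p$, $V=B|x|^{-\nu}$. Here $A,B>0$. Since the sequence $r_k$ was arbitrary, \eqref{grad} follows.
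\end{proof}

\section{Symmetry of the solutions}\label{s4}

In this section $(u,v)$ is a fast decaying positive solution in $\R^N\setminus\{0\}$. For $\lambda\le0$ we write
\[
T_\lambda=\{x_1=\lambda\},\qquad\Sigma_\lambda=\{x_1<\lambda\},\qquad x_\lambda=(2\lambda-x_1,x_2,\dots,x_N),
\]
and $g_\lambda(x)=g(x_\lambda)$ for any function $g$. The pair $(u_\lambda,v_\lambda)$ solves \eqref{sys} away from the point $0_\lambda$. Note that $|x|\ge|x_\lambda|$ in $\Sigma_\lambda$. By Theorem \ref{decay}, we can fix $R_0\geq2$ such that $\nabla u$ and $\nabla v$ do not vanish for $|x|\ge R_0$.

Lemmas \ref{point}, \ref{conn} and \ref{poin} are stated for $u$. They also hold for $v$, with $q$ in place of $p$.

\subsection{The singular point and the critical set}

\begin{lem}\label{point}
For every $k>0$ we have $\min\{u,k\}\in W^{1,p}_{loc}(\R^N)$, and
\begin{equation}\label{weak}
\int|\nabla u|^{p-2}\nabla u\cdot\nabla\varphi=\int v^a\varphi
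\end{equation}
for every bounded, nonnegative, compactly supported $\varphi\in W^{1,p}(\R^N)$ that vanishes on $\{u\ge k\}$. Moreover, $u\ge\min_{\partial B_r}u$ in $B_r\setminus\{0\}$ for every $r>0$. If $u$ and $v$ are bounded near $0$, the singularity is removable.
\end{lem}

\begin{proof}
Let $\psi_\varepsilon$ be a standard cut-off function, equal to $0$ in $B_\varepsilon$ and to $1$ outside $B_{2\varepsilon}$. Then $\int|\nabla\psi_\varepsilon|^p\le C\varepsilon^{N-p}\to0$. We test the first equation with $(k-u)^+\zeta^p$, where $\zeta=\eta\psi_\varepsilon$ and $0\le\eta\in C_c^\infty(\R^N)$. This gives
\[
\int_{\{u<k\}}|\nabla u|^p\zeta^p\le Ck^p\int|\nabla\zeta|^p,
\]
and the first claim follows as $\varepsilon\to0$. Testing with $\varphi\psi_\varepsilon$ and letting $\varepsilon\to0$, we obtain \eqref{weak}.

For $k=\min_{\partial B_r}u$, take $\varphi=(k-u)^+\chi_{B_r}$ in \eqref{weak}. We get $-\int|\nabla\varphi|^p\ge0$, so $\varphi=0$. Finally, if $u$ and $v$ are bounded, we take $k$ large and use Remark \ref{reg}(a).
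\end{proof}

The next two lemmas are variants of results in \cite{DS}.

\begin{lem}\label{conn}
Let $\lambda<0$, and assume that $\partial_1u\ge0$ on $T_\lambda$. Then the open set $G=\{x\in\Sigma_\lambda:\nabla u(x)\ne0\}$ is connected, and $\Sigma_\lambda\setminus G$ has measure zero.
\end{lem}

\begin{proof}
By Remark \ref{reg}(c), the continuous field $\sigma=|\nabla u|^{p-2}\nabla u$ belongs to $W^{1,2}_{loc}(\R^N\setminus\{0\})$. We have $\operatorname{div}\sigma=-v^a<0$ almost everywhere, while $D\sigma=0$ almost everywhere on $\{\sigma=0\}$. Hence $\{\sigma=0\}$ has measure zero.

One component of $G$ contains the connected set $\Sigma_\lambda\setminus\overline{B}_{R_0}$. Suppose that $G$ has another component $G'$, which is then bounded. Let
\[
\varphi_\varepsilon=\min\{(|\sigma|/\varepsilon-1)^+,1\}\,\chi_{G'} .
\]
Near each point of $\overline{\Sigma}_\lambda$, either $\chi_{G'}$ is constant in $\Sigma_\lambda$ or the first factor vanishes. Thus $\varphi_\varepsilon\in W^{1,2}(\Sigma_\lambda)$, and it has bounded support. Since $\sigma_1\ge0$ on $T_\lambda$,
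\[
\int_{\Sigma_\lambda}v^a\varphi_\varepsilon
=\int_{\Sigma_\lambda}\sigma\cdot\nabla\varphi_\varepsilon-\int_{T_\lambda}\sigma_1\varphi_\varepsilon
\le2\int_{G'\cap\{\varepsilon<|\sigma|<2\varepsilon\}}|D\sigma| .
\]
The last integral tends to zero with $\varepsilon$. Therefore $\int_{G'}v^a=0$, a contradiction.
\end{proof}

For a function $w$ we set
\[
E_p(w):=\int(|\nabla u|+|\nabla w|)^{p-2}|\nabla w|^2 ,
\]
where the integrand is zero when $\nabla w=0$. We define $E_q$ in the same way, with $v$ and $q$.

\begin{lem}\label{poin}
Let $K\subset\R^N\setminus\{0\}$ be compact, and let $M,\varepsilon>0$. There is $\delta>0$ such that
\[
\int w^2\le\varepsilon E_p(w)
\]
for every $w\in W^{1,p}(\R^N)$ with $0\le w\le M$, $w=0$ outside $K$, and $|\{w>0\}|\le\delta$.
\end{lem}

\begin{proof}
Write $X=\int w^2$ and $E=E_p(w)$. Recall that $\nabla u$ is bounded on $K$.

\textbf{Case 1: $p\le2$.} The integrand of $E$ is at least $c|\nabla w|^2$ where $|\nabla w|\le1$, and at least $c|\nabla w|$ elsewhere. Hence $\int w|\nabla w|\le X+CE$. The Sobolev inequality in $W^{1,1}$, applied to $w^2$, gives $X\le C\delta^{1/N}(X+E)$. This proves the claim.

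\textbf{Case 2: $p>2$.} Let $c_0=\min_Kv^a>0$. Testing the first equation with $w^2$, we get
\[
c_0X\le2\int w|\nabla u|^{p-1}|\nabla w|\le2\Big(\int|\nabla u|^pw^2\Big)^{1/2}E^{1/2}.
\]
Given $t>0$, choose $\zeta\in C_c^\infty(\{|\nabla u|>t/2\})$ with $0\le\zeta\le1$ and $\zeta=1$ on $K\cap\{|\nabla u|\ge t\}$. The Poincar\'e inequality for $\zeta w$, which vanishes outside a set of measure at most $\delta$, gives
\[
\int|\nabla u|^pw^2\le t^pX+C\int(\zeta w)^2\le t^pX+C_t\delta^{2/N}(X+E).
\]
Choose $\delta$ so that $C_t\delta^{2/N}\le t^p$. Then $c_0^2X^2\le4t^p(2X+E)E$. If $t$ is small enough, this implies $X\le\varepsilon E$.
\end{proof}

\subsection{A comparison principle at infinity}

\begin{prop}\label{ext}
There is $R>R_0$ with the following property. If $\lambda\le0$, and $u\le u_\lambda$ and $v\le v_\lambda$ on $\Sigma_\lambda\cap\partial B_R(0_\lambda)$, then both inequalities hold in $\Omega_\lambda:=\Sigma_\lambda\setminus\overline{B}_R(0_\lambda)$.
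\end{prop}

\begin{proof}
Since $a\nu>N$, we can choose $\theta,\vartheta\in(0,1)$ with
\[
(a-\vartheta)\nu>N,\qquad\theta\mu_p<\vartheta\nu .
\]
Let $W=u^\theta$ and $Z=v^\vartheta$. By \eqref{size}, for $|x|\ge R_0$ we have $Z\le CW\le C$, and $|x|^Nv^{a-\vartheta}\to0$ at infinity. Put
\[
S=\sup_{\Omega_\lambda}(W-W_\lambda)^+,\qquad S'=\sup_{\Omega_\lambda}(Z-Z_\lambda)^+ .
\]
All constants below are independent of $\lambda$ and $R$.

A direct computation gives, with $\gamma=(1-\theta)(p-1)$,
\[
-\Delta_pW=\frac\gamma\theta\,\frac{|\nabla W|^p}W+\theta^{p-1}u^{-\gamma}v^a,
\qquad
\frac{|\nabla W|^p}W=\theta^pu^{-\gamma}\frac{|\nabla u|^p}u .
\]
Suppose that $S>0$. Since $W\to0$ at infinity and $W\le W_\lambda$ on $\partial\Omega_\lambda$, the supremum is attained at some $x\in\Omega_\lambda$. We have $|x|\ge|x_\lambda|>R$, so $W$ and $W_\lambda$ are $C^2$ near $x$. At this point $\nabla W=\nabla W_\lambda\ne0$ and $-\Delta_pW\ge-\Delta_pW_\lambda$. Therefore
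\begin{align*}
\frac\gamma\theta|\nabla W|^p\Big(\frac1{W_\lambda}-\frac1W\Big)
&\le\theta^{p-1}\big(u^{-\gamma}v^a-u_\lambda^{-\gamma}v_\lambda^a\big)\\
&\le\theta^{p-1}u^{-\gamma}(v^a-v_\lambda^a),
\end{align*}
where we used $u_\lambda(x)<u(x)$. We also have $W_\lambda(x)<W(x)$, and $1-y^k\le\max\{1,k\}(1-y)^+$ for $y\geq0$, $k>0$. It follows that, at $x$,
\begin{equation}\label{key}
\gamma\,\frac{|\nabla u|^p}u\,\frac SW\le v^a-v_\lambda^a\le Cv^a\,\frac{S'}Z .
\end{equation}
By Theorem \ref{decay}, $|\nabla u|^p/u\asymp|x|^{-N}$. Hence
\begin{equation}\label{one}
S\le C\Big(\sup_{|x|\ge R}|x|^Nv^{a-\vartheta}\Big)S' .
\end{equation}
This inequality is trivial if $S=0$.

If $S'>0$, the argument leading to \eqref{key} applies to the second equation. It gives a point $y\in\Omega_\lambda$ at which
\[
S'\le C\,\frac{u^bv}{|\nabla v|^q}\,\frac ZW\,S .
\]
By Theorem \ref{decay}, $u^bv/|\nabla v|^q\le C\tau(|y|)\le C$, with $\tau$ as in \eqref{tau}. Thus $S'\le CS$ in all cases. If $R$ is large, this and \eqref{one} force $S=S'=0$.
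\end{proof}

\subsection{Moving the planes}

\begin{proof}[Proof of Theorem \ref{sym}]
Fix $R$ as in Proposition \ref{ext}, and consider the property
\begin{equation}\label{P}\tag{$\mathcal P_\lambda$}
u\le u_\lambda\quad\text{and}\quad v\le v_\lambda\qquad\text{in }\Sigma_\lambda\setminus\{0_\lambda\}.
\end{equation}
By Lemma \ref{point}, $u_\lambda$ and $v_\lambda$ have a positive lower bound in $\overline{B}_R(0_\lambda)\setminus\{0_\lambda\}$ that does not depend on $\lambda$. Since $u,v\to0$ at infinity, Proposition \ref{ext} shows that \eqref{P} holds for all sufficiently negative $\lambda$. Let
\[
\lambda_0=\sup\{\bar\lambda<0:\ \eqref{P}\text{ holds for all }\lambda\le\bar\lambda\}.
\]
By continuity, $(\mathcal P_{\lambda_0})$ holds. We claim that if $\lambda_0<0$, then $u=u_{\lambda_0}$ and $v=v_{\lambda_0}$. Suppose that $\lambda_0<0$ and that this is false.

\textbf{Step 1: strict inequalities at $\lambda_0$.} By $(\mathcal P_{\lambda_0})$, we have $\partial_1u\ge0$ on $T_{\lambda_0}$. Let $G$ be the set in Lemma \ref{conn}. Then $G\setminus\{0_{\lambda_0}\}$ is connected. We have $-\Delta_pu\le-\Delta_pu_{\lambda_0}$ there, and at a point where $u=u_{\lambda_0}$ the two gradients agree and do not vanish. By Remark \ref{reg}(b), either $u=u_{\lambda_0}$ or $u<u_{\lambda_0}$ throughout $G\setminus\{0_{\lambda_0}\}$.

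In the first case $u=u_{\lambda_0}$ everywhere, because $G$ is dense. The first equation then gives $v=v_{\lambda_0}$, contrary to our assumption. So the second case occurs, and the same reasoning applies to $v$. Consequently
\begin{equation}\label{strict}
u<u_{\lambda_0},\qquad v<v_{\lambda_0}
\end{equation}
almost everywhere in $\Sigma_{\lambda_0}$, and at every point of $\Sigma_{\lambda_0}\setminus\{0_{\lambda_0}\}$ with $|x|\ge R_0$. By Hopf's lemma,
\begin{equation}\label{hopf}
\partial_1u>0,\qquad\partial_1v>0\qquad\text{on }T_{\lambda_0}\cap\{|x|>R_0\}.
\end{equation}

\textbf{Step 2: the exterior region.} For $\lambda>\lambda_0$ close to $\lambda_0$, we have $u\le u_\lambda$ and $v\le v_\lambda$ on $\Sigma_\lambda\cap\partial B_R(0_\lambda)$. Indeed, suppose that the first inequality fails at points $x^k$, with $\lambda_k\downarrow\lambda_0$. A subsequence converges to a point $x\in\overline{\Sigma}_{\lambda_0}$ with $|x|\ge|x_{\lambda_0}|=R$ and $u(x)\ge u_{\lambda_0}(x)$. By \eqref{strict}, $x\in T_{\lambda_0}$. The mean value theorem then gives $\partial_1u(x)\le0$, against \eqref{hopf}. The second inequality is proved in the same way. By Proposition \ref{ext}, both hold in $\Omega_\lambda$.

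\textbf{Step 3: the bounded region.} Let $\lambda\in(\lambda_0,\lambda_0/2)$ be as in Step 2. The set $D_\lambda=\Sigma_\lambda\cap B_R(0_\lambda)$ is contained in the compact set
\[
K=\{x_1\le\lambda_0/2,\ |x|\le R+2|\lambda_0|\},
\]
which does not contain the origin. Put
\[
w=(u-u_\lambda)^+\chi_{D_\lambda},\qquad z=(v-v_\lambda)^+\chi_{D_\lambda}.
\]
These functions are bounded independently of $\lambda$. By Step 2 and Lemma \ref{point} with $k>\max_Ku$, the function $w$ belongs to $W^{1,p}(\R^N)$ and can be used to test the equations of both $u$ and $u_\lambda$. We subtract the two identities and use
\[
(|\xi|^{p-2}\xi-|\xi'|^{p-2}\xi')\cdot(\xi-\xi')\ge c\,(|\xi|+|\xi-\xi'|)^{p-2}|\xi-\xi'|^2 .
\]
Since $v^a-v_\lambda^a\le\max\{1,a\}v^{a-1}z\le Cz$ in $D_\lambda$, we get $E_p(w)\le C\int wz$. In the same way, $E_q(z)\le C\int wz$. Here $C$ does not depend on $\lambda$.

By \eqref{strict} and dominated convergence, the measures of $\{w>0\}$ and $\{z>0\}$ tend to zero as $\lambda\downarrow\lambda_0$. Given $\varepsilon>0$, Lemma \ref{poin} therefore yields
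\[
\int(w^2+z^2)\le2C\varepsilon\int wz
\]
for all $\lambda$ close to $\lambda_0$. If $C\varepsilon<1$, this implies $w=z=0$.

Steps 2 and 3 show that \eqref{P} holds for all $\lambda$ slightly larger than $\lambda_0$. This contradicts the definition of $\lambda_0$ and proves the claim.

If $\lambda_0<0$, the solution is thus symmetric with respect to $T_{\lambda_0}$. It is then bounded near $0$, so the singularity is removable. The same alternative holds when the planes come from $x_1=+\infty$. If both procedures reach $\{x_1=0\}$, the two opposite inequalities give symmetry with respect to this hyperplane.
\end{proof}

\section{Radial solutions and proof of the main results}\label{s5}

For a radial solution put $m=-r^{N-1}|u'|^{p-2}u'$ and $n=-r^{N-1}|v'|^{q-2}v'$. Where $m,n>0$, system \eqref{sys} reads
\begin{equation}\label{ode}
\begin{aligned}
u'&=-(r^{1-N}m)^{\frac1{p-1}},& m'&=r^{N-1}v^a,\\
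v'&=-(r^{1-N}n)^{\frac1{q-1}},& n'&=r^{N-1}u^b .
\end{aligned}
\end{equation}
The right-hand sides are smooth when $r$ and the four unknowns are positive.

\begin{lem}\label{rad}
Let $(u,v)$ be a positive radial solution in $\R^N\setminus\{0\}$, with $u$ and $v$ nonincreasing. Then $m,n>0$, $u\le Cr^{-\alpha}$ and $v\le Cr^{-\beta}$. If $\alpha<\mu_p$ and $\beta<\mu_q$, then $m(0^+)=n(0^+)=0$.
\end{lem}

\begin{proof}
The function $m$ is nonnegative and strictly increasing. Hence $m(r)\ge r^Nv(r)^a/N$ and
\begin{equation}\label{um}
u(r)\ge I_pm(r)\ge\mu_p^{-1}r^{-\mu_p}m(r)^{\frac1{p-1}} .
\end{equation}
By \eqref{ab}, this gives $(r^\alpha u)^{p-1}\ge c(r^\beta v)^a$. Likewise $(r^\beta v)^{q-1}\ge c(r^\alpha u)^b$. Since $\Lambda>1$, both $r^\alpha u$ and $r^\beta v$ are bounded. Now \eqref{um} gives $m(r)\le Cr^{(\mu_p-\alpha)(p-1)}$, and the same argument applies to $n$.
\end{proof}

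System \eqref{ode} is cyclic, so certain sign patterns of a difference of solutions are preserved; see \cite{MPS} for the general theory. We only need the following elementary case.

\begin{lem}\label{cones}
Let two solutions to \eqref{ode} have all components positive on an open interval $J$. Denote their difference by $(\hat u,\hat m,\hat v,\hat n)$, and let $r_1\in J$.
\begin{itemize}
\item[(i)] If $\hat u,\hat n,-\hat v,-\hat m$ are nonnegative at $r_1$, they are nonnegative on $J\cap[r_1,\infty)$.
\item[(ii)] If $\hat u,\hat m,-\hat v,-\hat n$ are nonnegative at $r_1$, they are nonnegative and nonincreasing on $J\cap(0,r_1]$.
\end{itemize}
\end{lem}

\begin{proof}
We have $\hat u'=-c_1\hat m$, $\hat m'=c_2\hat v$, $\hat v'=-c_3\hat n$ and $\hat n'=c_4\hat u$, with positive continuous coefficients $c_i$. The four functions in (i) thus solve a linear system with nonnegative coefficients. So do the four functions in (ii), in the variable $-r$.
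\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The inequalities $\alpha<\mu_p$ and $\beta<\mu_q$ are part of Theorem \ref{decay}.

\textbf{Symmetry.} Theorem \ref{sym} holds in every direction. If the singularity is not removable, $u$ and $v$ are therefore radial about $0$. Otherwise, let $x_0$ be the common point of the hyperplanes of symmetry in the $N$ coordinate directions. Then $u$ is even about $x_0$. A hyperplane of symmetry that missed $x_0$ would give a second, parallel one, and $u$ would be periodic. This is impossible, so $u$ and $v$ are radial about $x_0$. After a translation we may assume that $x_0=0$.

By Lemma \ref{point}, $u$ and $v$ are nonincreasing. Lemma \ref{rad} then gives (i), together with the formulas
\[
u=I_pm,\quad v=I_qn,\quad m(r)=\int_0^rt^{N-1}v^a\,dt,\quad n(r)=\int_0^rt^{N-1}u^b\,dt .
\]

\textbf{Limits at infinity.} Since $a\nu>N$, the function $m$ has a finite limit $A>0$. Hence $r^{\mu_p}u\to A^{1/(p-1)}/\mu_p$. In the three cases $b\mu_p<N$, $b\mu_p=N$ and $b\mu_p>N$, the function $n$ is then asymptotic to a positive multiple of $r^{N-b\mu_p}$, $\log r$ and $1$, respectively. This gives (ii).

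\textbf{Uniqueness.} Scaling multiplies $A$ by $\ell^{a\beta-N}$, and $a\beta<N$. So it suffices to show that two radial fast decaying solutions $(u_i,m_i,v_i,n_i)$, $i=1,2$, with $A=1$ coincide. For $r\ge1$ put
\[
\eta(r)=\sup_{t\ge r}\Big|\log\frac{n_1(t)}{n_2(t)}\Big|,\qquad
\varepsilon(r)=\int_r^\infty t^{N-1}(v_1^a+v_2^a)\,dt .
\]
The function $\eta$ is bounded, and $\varepsilon(r)\to0$. On $[r,\infty)$ we have $|\log(v_1/v_2)|\le\eta(r)/(q-1)$. Since $m_i(t)=1-\int_t^\infty s^{N-1}v_i^a\,ds$, we deduce, for large $r$, that
\[
|m_1-m_2|\le C\varepsilon(r)\eta(r),\qquad|\log(u_1/u_2)|\le C\varepsilon(r)\eta(r)\qquad\text{on }[r,\infty).
\]

Suppose that $n_1(r)=n_2(r)$ for arbitrarily large $r$. For such an $r$, the formula $n_i(t)=n_i(r)+\int_r^ts^{N-1}u_i^b\,ds$ gives $\eta(r)\le C\varepsilon(r)\eta(r)$. Thus $\eta(r)=0$ if $r$ is large enough. The two solutions then agree on $[r,\infty)$, and hence everywhere, by uniqueness for \eqref{ode}.

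Otherwise we may assume that $n_1<n_2$ on some half-line $[r_1,\infty)$. On this half-line we obtain in turn $v_1<v_2$, $m_1>m_2$ and $u_1>u_2$. By Lemma \ref{cones}(ii), $m_1-m_2\ge m_1(r_1)-m_2(r_1)>0$ on $(0,r_1]$. This contradicts $m_1(0^+)=m_2(0^+)=0$, and (iii) is proved.
\end{proof}

The proof of Theorem \ref{exist} requires two shooting arguments. The first one is standard, see \cite{BVG}.

\begin{lem}\label{dir}
If the parameters are subcritical, there is a radial solution $(U,V)$ that is positive and strictly decreasing in $B_1$ and vanishes on $\partial B_1$.
\end{lem}

\begin{proof}
For $s>0$, solve \eqref{ode} with $u(0)=1$, $v(0)=s$ and $m(0)=n(0)=0$, as long as $u,v>0$. The solution is obtained near $0$ by contraction, and it depends continuously on $s$. Consider the set of $s$ for which $v$ vanishes strictly before $u$, and the set for which $u$ vanishes strictly before $v$. They are disjoint, and they are open because $u',v'<0$.

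For small $s$ we have $u\ge1/2$ as long as $r\le1$, so $v\le s-cr^{q/(q-1)}$. Thus the first set contains all small $s$. By scaling and by the symmetric argument, the second set contains all large $s$. Hence some $s$ belongs to neither set. By assumption the corresponding solution does not stay positive, so $u$ and $v$ vanish at the same radius. We rescale this radius to $1$.
\end{proof}

\begin{lem}\label{neu}
Assume that $\alpha<\mu_p$ and $\beta<\mu_q$. Then \eqref{ode} has a solution with all components positive on an interval $(r_0,\infty)$, such that $u\le Cr^{-\mu_p}$ and either $r_0=0$, or $r_0>0$ and $m(r_0)=n(r_0)=0$.
\end{lem}

\begin{proof}
We first check that $a\nu>N$. If $b\mu_p>N$, this follows from \eqref{order}. Otherwise \eqref{ab} gives
\[
a\nu=a\beta+\frac{ab}{q-1}(\mu_p-\alpha)>p+(p-1)\alpha+(p-1)(\mu_p-\alpha)=N .
\]

Let $\varepsilon,A>0$ be small, and let $s_*=(\varepsilon A)^{(q-1)/a}$. Since $\Lambda>1$, we have $A^{b/(p-1)}/s_*\to0$ as $A\to0$ with $\varepsilon$ fixed. We assume that this ratio is at most $1$. For $s\in[0,s_*]$ and a continuous function $m:[1,\infty)\to[A/2,A]$, define
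\[
u=I_pm,\qquad n(r)=s+\int_1^rt^{N-1}u^b\,dt,\qquad v=I_qn,
\]
\[
(\mathcal Tm)(r)=A-\int_r^\infty t^{N-1}v^a\,dt .
\]
Since $a\nu>N$, we have
\[
\int_1^\infty t^{N-1}v^a\,dt\le C\big(s+A^{\frac b{p-1}}\big)^{\frac a{q-1}}\le C\varepsilon A .
\]
If $\|m_1-m_2\|_\infty=dA$, then $d\le1/2$ and $|\log(m_1/m_2)|\le2d$. Hence $|\log(v_1^a/v_2^a)|\le2\Lambda d$, and $\|\mathcal Tm_1-\mathcal Tm_2\|_\infty\le C\varepsilon dA$. We fix $\varepsilon$ so small that $\mathcal T$ is a contraction of this set of functions into itself.

The fixed point gives a solution to \eqref{ode} on $(1,\infty)$ that depends continuously on $s$. Extend it to the maximal interval $(r_0,\infty)$ on which $m,n>0$. There $m\le A$, so $u\le CA^{1/(p-1)}r^{-\mu_p}$. If $r_0>0$, all components have finite limits at $r_0$, and $m(r_0)n(r_0)=0$. Define
\begin{align*}
S_m&=\{s:\ r_0>0,\ m(r_0)=0<n(r_0)\},\\
S_n&=\{s:\ r_0>0,\ n(r_0)=0<m(r_0)\}.
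\end{align*}
These sets are disjoint. They are open in $[0,s_*]$, because $m'$ and $n'$ are bounded and bounded away from zero near $r_0$. Clearly $0\in S_n$.

We show that $s_*\in S_m$ if $A$ is small. Let $s=s_*$ and $r_*\in(0,1)$. For $r>\max\{r_0,r_*\}$ and $A$ small, depending on $r_*$, we have
\[
n(r)\ge s_*-C(r_*)A^{\frac b{p-1}}\ge s_*/2 .
\]
For these $r$ it follows that $v\ge cs_*^{1/(q-1)}r^{-\mu_q}$, and then
\[
m(r)\le A\big(1-c\varepsilon r^{N-a\mu_q}\big),
\]
with $c$ independent of $r_*$ and $A$. Since $a\mu_q\geq a\nu>N$, we can choose $r_*$ so that the right-hand side is negative at $r_*$. Then $r_0>r_*$ and $n(r_0)>0$, as claimed.

By connectedness, some $s\in[0,s_*]$ lies outside $S_m\cup S_n$. It gives the required solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
By Theorem \ref{main}, only existence has to be proved. Assume that $\alpha<\mu_p$ and $\beta<\mu_q$, and let $(u,m,v,n)$ be given by Lemma \ref{neu}. If $r_0=0$, we have a fast decaying solution in $\R^N\setminus\{0\}$. It is singular, because the parameters are subcritical. It remains to exclude $r_0>0$.

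Suppose that $r_0>0$. With $(U,V)$ from Lemma \ref{dir} and $\rho>r_0$, consider the solution $(\rho^{-\alpha}U(r/\rho),\rho^{-\beta}V(r/\rho))$ in $B_\rho$. Subtract $(u,m,v,n)$ from the corresponding solution to \eqref{ode}, and call the difference $(\hat u,\hat m,\hat v,\hat n)$. It is defined on $[r_0,\rho]$, and
\begin{equation}\label{ends}
\hat m(r_0)>0,\quad\hat n(r_0)>0,\qquad\hat u(\rho)<0,\quad\hat v(\rho)<0 .
\end{equation}

All zeros of $\hat u$ in $(r_0,\rho)$ are simple. Indeed, at a multiple zero $r_1$ we would have $\hat u=\hat m=0$. If $\hat v(r_1)\hat n(r_1)\le0$, then Lemma \ref{cones}(i), applied to the difference or to its negative, gives $\hat u(\rho)\hat v(\rho)\le0$. If $\hat v(r_1)\hat n(r_1)\ge0$, then Lemma \ref{cones}(ii) gives $\hat m(r_0)\hat n(r_0)\le0$. Both conclusions contradict \eqref{ends}.

Let $\mathcal N(\rho)$ be the number of zeros of $\hat u$ in $(r_0,\rho)$ at which $\hat u'>0$. By \eqref{ends}, we have $\hat u'(r_0)<0$ and $\hat u(\rho)<0$. Such zeros therefore stay away from both endpoints, locally uniformly in $\rho$. Since they are simple, $\mathcal N$ is constant on $(r_0,\infty)$.

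For $\rho$ close to $r_0$ we have $\hat u<0$ on $[r_0,\rho]$, so $\mathcal N(\rho)=0$. For large $\rho$ we have $\hat u(r_0)<0$, while
\[
\hat u(\rho/2)\ge\rho^{-\alpha}U(1/2)-C\rho^{-\mu_p}>0 .
\]
Hence $\mathcal N(\rho)\ge1$, which is a contradiction.
\end{proof}

\begin{rem}\label{open}
Fix $p$ and $q$. By \eqref{ab}, the admissible pairs $(a,b)$ are parametrized by $(\alpha,\beta)\in(0,\infty)^2$. The subcritical pairs form an open set. Indeed, positive radial solutions in $\R^N$ are decreasing. If we normalize them by $u(0)^{1/\alpha}+v(0)^{1/\beta}=1$, they pass to the limit when the exponents converge, by Remark \ref{reg}(a).

Every pair with $\alpha=\mu_p$ and $\beta<\mu_q$ is subcritical. For a positive radial solution, Lemma \ref{barrier}(i) would give in turn $u\ge cr^{-\alpha}$, $v\ge cr^{-\beta}$ and $u\ge cr^{-\alpha}(\log r)^{1/(p-1)}$ for large $r$, against Lemma \ref{rad}. Hence Theorem \ref{exist} produces a singular solution whenever $\beta<\mu_q$ and $\alpha$ is slightly smaller than $\mu_p$.
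\end{rem}

\end{document}
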